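\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{hypothesis}[lemma]{Hypothesis}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\im}{{\rm i}}
\newcommand{\eps}{\epsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\title{Almost global stability for Hamiltonian PDEs on flat tori:\\
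resonant chains and quasilinear Klein--Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the abstract almost global existence theorem of Bambusi, Feola and Montalto. Superlinear growth of the frequencies is no longer required, and Bourgain's cluster decomposition is replaced by a weaker condition on chains of resonances. An example shows that this condition cannot be dropped. We verify it for the Klein--Gordon equation on every flat torus and for almost every mass. We then treat quasilinear Hamiltonian Klein--Gordon equations on these tori, in any dimension: for every $r$ and every large integer $s$, data of size $\eps$ in $H^s\times H^{s-1}$ generate solutions which exist, and keep size $\eps$ in the same space, for a time $\eps^{-r}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a Hamiltonian PDE on a compact manifold near an elliptic equilibrium. One speaks of \emph{almost global existence} if, for every $r$ and for $s$ large, data of size $\eps$ in $H^s$ generate solutions defined for a time $\eps^{-r}$. One speaks of \emph{almost global stability} if in addition the $H^s$ norm remains $O(\eps)$ during this time.

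Stability is known for many semilinear equations in dimension one \cite{Bou96,Bam03,BG06} and for the Klein--Gordon equation on Zoll manifolds \cite{BDGS}. Delort proved it for quasilinear Klein--Gordon equations on the circle and on spheres \cite{Del12,Del15}. The normal form results among these rest on lower bounds for the small divisors in terms of the third largest index. On a torus of dimension $d\geq2$ one can usually prove only
\begin{equation}\label{weak}
|\omega_{j_1}\pm\dots\pm\omega_{j_p}|\geq\gamma\,(\max_l\jap{j_l})^{-\tau},
\end{equation}
which produces a loss of derivatives.

Bambusi, Feola and Montalto \cite{BFM} showed that \eqref{weak} gives stability for semilinear equations if $\omega_j\simeq|j|^\beta$ with $\beta>1$ and the modes split into Bourgain clusters. See \cite{BFLM} for other manifolds and \cite{YL} for some equations with $\beta<1$. As pointed out in \cite{BFM}, this leaves out the Klein--Gordon equation, for which $\beta=1$.

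For the semilinear Klein--Gordon equation, almost global existence was proved on $\T^d$ by Bernier, Faou and Gr\'ebert \cite{BFG}, and on every compact manifold by Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI}. Both papers keep the solution small only in a norm weaker than the one required of the data. Polynomial upper bounds on the high norms are obtained in \cite{FM}. For quasilinear Klein--Gordon equations on $\T^d$, $d\geq2$, the results I am aware of give a fixed power of $\eps^{-1}$. For instance, Feola, Gr\'ebert and Iandoli \cite{FGI} reach a time of essentially $\eps^{-8/3}$ for cubic nonlinearities and $d\geq3$.

\medskip
The first result of this paper is an abstract stability theorem (Theorem \ref{main}) which contains that of \cite{BFM}. It allows any $\beta>0$. In place of clusters it asks only that a high mode cannot leave its dyadic shell by a chain of resonant interactions with modes of size at most $N$. Some condition of this kind is needed: \emph{the nonresonance condition \eqref{weak} alone does not imply stability}, even for $d=\beta=2$ (Proposition \ref{counter}).

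We then verify the new condition for the Klein--Gordon frequencies on an arbitrary flat torus, for almost every mass (Theorem \ref{KG}). No Diophantine assumption on the torus is made. This removes the loss of regularity from \cite{BFG} and, on flat tori, from \cite{BBGI}.

The geometry behind this verification is strong enough to dispense with semilinearity. In Theorem \ref{QL} we prove, for every flat torus and almost every $m>0$, \emph{almost global existence and stability for}
\begin{equation}\label{intro}
\psi_{tt}-\Delta\psi+m\psi+\frac{\partial F}{\partial\psi}
-\sum_{a=0}^d\partial_a\frac{\partial F}{\partial(\partial_a\psi)}=0,\qquad\partial_0=\partial_t,
\end{equation}
\emph{where $F(x,\psi,\partial_t\psi,\nabla\psi)$ is any smooth real function with a zero of order three.} To my knowledge, even the existence statement is new for $d\geq2$.

\medskip
The mechanism is as follows. A high frequency wave packet travels at essentially the speed of light. It resonates with a family of low frequency waves when the projection of its velocity on the span of their wave vectors equals their common phase velocity $v$. The resonance leaves the transverse momentum $\xi^\perp$ unchanged, and $|\xi|^2(1-|v|^2)\approx|\xi^\perp|^2$. So the frequency cannot drift unless $|v|$ is very close to $1$, and this is excluded by the choice of the mass. From this we construct a smooth dyadic cutoff which is exactly invariant under all resonances. In the quasilinear case we deform the cutoff into a space-time operator that almost commutes with the linearized equation.

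Several ingredients have known ancestors. The confinement of resonant chains goes back to Nekhoroshev \cite{Nek} and Bourgain \cite{Bou99}; see \cite{BLM} for a pseudodifferential version. Related nondegeneracy conditions near the light cone appear in the construction of quasiperiodic solutions of wave equations \cite{BB,BM}. Condition \eqref{weak} for Klein--Gordon is due to Delort and Szeftel \cite{DS}, and is used with groups of nearby frequencies in \cite{BBGI}; we include a proof. Lemma \ref{modul} is a form of the modulated Fourier expansion \cite{CHL}, and Lemma \ref{para} is a form of Bony's paralinearization \cite{Bony}. Our counterexample uses resonant transport, which is familiar for linear time dependent equations \cite{Mas}.

As in \cite{BFM}, the index $s$ has to be large depending on $r$. Quasilinear equations with $\beta>1$ and manifolds which are not flat are not treated here.

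\section{The abstract theorem}

\subsection{Phase space}

Let $\LL\subset\R^d$ be a lattice (in \cite{BFM}, $\LL=\Z^d$), and let $\jap j=(1+|j|^2)^{1/2}$. The space $\ell^2_s$ consists of the complex sequences $u=(u_j)_{j\in\LL}$ with $\|u\|_s^2:=\sum\jap j^{2s}|u_j|^2<\infty$. The vector field of a real function $H$ is $(X_H)_j=\im\,\partial H/\partial\bar u_j$, and $\{f,g\}:=df\,X_g$. We write $\Pi_{\leq N}$ and $\Pi_{>N}$ for the projectors on the modes $|j|\leq N$ and $|j|>N$.

Put $u_j^+=u_j$ and $u_j^-=\bar u_j$. A multi-index of length $p$ is a sequence $J=(j_l,\sigma_l)_{l=1}^p$ with $j_l\in\LL$ and $\sigma_l=\pm1$. Its monomial is $u^J=\prod u_{j_l}^{\sigma_l}$ and its momentum is $\sum\sigma_lj_l$.

\subsection{The class of perturbations}

We use the class of \cite{BFM}. Let $\cP_p$ be the space of real valued polynomials $P=\sum P_Ju^J$, summed over the multi-indices of length $p$ and zero momentum, with symmetric coefficients and $\|P\|:=\sup|P_J|<\infty$. For $s>d/2$ and $P\in\cP_p$, $Q\in\cP_{p'}$ one has
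\begin{equation}\label{poly}
\|X_P(u)\|_s\lesssim\|P\|\,\|u\|_s^{p-1},\qquad\|\{P,Q\}\|\lesssim\|P\|\,\|Q\|.
\end{equation}
The first bound holds because $\ell^2_s$ is a convolution algebra. The second holds because the momentum determines the contracted index.

A real function $P$ is of class $\cP$ if its Taylor terms at $0$ belong to the spaces $\cP_p$ and, for all large $s$, $X_P$ is a smooth map from a neighborhood of $0$ in $\ell^2_s$ to $\ell^2_s$. We study
\begin{equation}\label{ham}
H=H_0+P,\qquad H_0=\sum_j\omega_j|u_j|^2,\qquad\omega_j\in\R .
\end{equation}
The divisor of $J$ is $\Omega(J):=\sum\sigma_l\omega_{j_l}$, so that $\{u^J,H_0\}=\im\Omega(J)u^J$.

\subsection{Statement of the main result}

A family of subsets of $\LL$ is \emph{dyadic} if there is $C$ such that $\sup\jap j\leq C\inf\jap j$ on each of them. A multi-index is \emph{balanced} for a partition $(\cC_n)$ of $\LL$ if $\sum_{l:\,j_l\in\cC_n}\sigma_l=0$ for all $n$. We set
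\[
\Sigma_q(N):=\{\pm\omega_{j_1}\pm\dots\pm\omega_{j_p}\ :\ 0\leq p\leq q,\ |j_l|\leq N\}.
\]

\begin{hypothesis}\label{hyp}
The frequencies have the following properties.
\begin{itemize}
\item[H.1] There is $\beta>0$ such that $\omega_j\simeq|j|^\beta$ for large $j$.
\item[H.2] There is a dyadic partition $(\cC_n)$ of $\LL$ with the following property. For every $q$ there is $\tau$ such that, for large $N$, every unbalanced multi-index of length $3\leq p\leq q$ with all $|j_l|\leq N$ satisfies $|\Omega(J)|\geq N^{-\tau}$.
\item[H.3] For every $q$ there is $\tau$ with the following property. For large $N$, consider the graph with vertices $\{|j|\geq N^\tau\}$ in which $i$ and $j$ are joined if
\[
|i-j|\leq qN\quad\text{and}\quad\dist\big(\omega_i-\omega_j,\Sigma_q(N)\big)\leq N^{-\tau}.
\]
Its connected components form a dyadic family, with a constant independent of $N$.
\end{itemize}
\end{hypothesis}

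\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}, and let $P\in\cP$ have a zero of order at least three at the origin. For every $r$ there is $s_r$ such that for every $s\geq s_r$ there are $\eps_0,C>0$ with the following property. If $\eps:=\|u_0\|_s<\eps_0$, the problem $\dot u=X_H(u)$, $u(0)=u_0$, has a unique solution in $C^0(I;\ell^2_s)\cap C^1(I;\ell^2_{s-\beta})$, where $I=[-\eps^{-r},\eps^{-r}]$, and
\[
\sup_{t\in I}\|u(t)\|_s\leq C\eps .
\]
\end{theorem}

\begin{remark}
The hypotheses of \cite{BFM} imply Hypothesis \ref{hyp}. Their F.1 is H.1 with $\beta>1$. Their F.2, NR.1 and NR.2 give H.2, with $\cC_n$ the level sets of $\omega$. Here NR.2 is read as it is used in that paper: a multi-index with zero divisor is balanced. Their F.3 provides a dyadic partition such that $|i-j|+|\omega_i-\omega_j|\gtrsim|i|^\delta+|j|^\delta$, for some $\delta>0$, whenever $i,j$ lie in different sets. Along an edge of our graph the left hand side is $O(N^\beta)$. So for $\tau>\beta/\delta$ each component lies in a single set, and H.3 holds.
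\end{remark}

\begin{proposition}\label{counter}
There are frequencies on $\Z^2$ satisfying H.1 with $\beta=2$ and H.2, and there is $P\in\cP_3$, with the following property. For every $s\geq3$ and every small $\eps$ there is a solution with
\[
\|u(0)\|_s\simeq\eps,\qquad\|u(\eps^{-7/2})\|_s\gtrsim\eps^{1-s/4}.
\]
\end{proposition}

\section{Normal form}

From now on, implicit constants may depend on $r$, $s$ and the equation, but not on $\eps$, $N$, or the dyadic parameter $\lambda$ used later. The letter $\kappa$ denotes exponents which may change from line to line. They may depend on $r$ and on the frequencies, but \emph{never on $s$}.

We use the normal form to construct an approximate integral of motion.

\begin{theorem}\label{NF}
Under the assumptions of Theorem \ref{main}, fix $r$ and a large $s$. For large $N$ there are a quadratic form $E_0\simeq\|u\|_s^2$ and a bounded polynomial $E$ on $\ell^2_s$ such that, for $\|u\|_s\leq\eps\ll1$,
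\[
|E-E_0|\lesssim N^\kappa\eps^3,\qquad|\{E,H\}|\lesssim N^\kappa\eps^3\big(\eps^r+N^{d-s}\big).
\]
\end{theorem}

\subsection{Formal integrals}

The following version of the classical Lie series construction will be used three times.

\begin{lemma}\label{lie}
Let $\mathfrak h$ be an ideal of a Lie algebra $\mathfrak g$. Let $H_0,E_0\in\mathfrak g$ commute, and let $H_1,\dots,H_r\in\mathfrak h$. Let $\cR,\Gamma:\mathfrak h\to\mathfrak h$ be linear maps with $[H_0,\Gamma f]=f-\cR f$. Then there are $f_n,E_n,Y_n$, $1\leq n\leq r$, such that
\begin{equation}\label{lieid}
\Big[\sum_{a=0}^rH_a,\sum_{b=0}^rE_b\Big]=\sum_{n=1}^rY_n+\sum_{\substack{1\leq a,b\leq r\\a+b>r}}[H_a,E_b].
\end{equation}
With $G_n:=\Gamma f_n$ and $Z_n:=\cR f_n$, they have the following form. Each is a universal linear combination of terms $\ad_{G_{a_1}}\cdots\ad_{G_{a_k}}X$, $k\geq0$, whose indices add up to $n$, where
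\begin{itemize}
\item for $f_n$: $X=H_b$ with $b\geq1$, or $X=Z_b-f_b$ with $b<n$;
\item for $E_n$: $X=E_0$;
\item for $Y_n$: $X=[Z_b,E_0]$.
\end{itemize}
\end{lemma}

\begin{proof}
Work with formal series in $x$, and put $H=\sum x^nH_n$ and $G=\sum_{n\geq1}x^nG_n$. The coefficient of $x^n$ in $e^{\ad_G}H$ is $[G_n,H_0]+f_n$, where $f_n$ involves only $G_1,\dots,G_{n-1}$. The choice $G_n=\Gamma f_n$ gives $[G_n,H_0]=Z_n-f_n$. Hence $f_n$ has the stated form, and $e^{\ad_G}H=H_0+Z$ with $Z=\sum x^nZ_n$.

Define $\sum x^nE_n:=e^{-\ad_G}E_0$ and $\sum x^nY_n:=e^{-\ad_G}[Z,E_0]$. Since $e^{-\ad_G}$ is an automorphism, $[H,\sum x^nE_n]=\sum x^nY_n$. Adding the coefficients of $x,\dots,x^r$ gives \eqref{lieid}.
\end{proof}

\subsection{A weight adapted to the resonances}

\begin{lemma}\label{weight}
For every $q$ there is $\tau'$ such that, for large $N$, there is a weight $w_j\simeq\jap j$ with the following property. Let $J$ have zero momentum and length $3\leq p\leq q$, let $|j_1|\geq\dots\geq|j_p|$, and assume $|\Omega(J)|<N^{-\tau'}$. Then, for $s\geq d$,
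\begin{equation}\label{wineq}
\Big|\sum_l\sigma_lw_{j_l}^{2s}\Big|\lesssim N^{d-s}\jap{j_1}^s\jap{j_2}^s\jap{j_3}^{s-d}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\tau$ from H.3. Increasing $\tau$ only shrinks the graph, so we may assume $\tau\geq2$. Put $M=N^\tau$. Consider the equivalence relation generated by the components of the graph and by those sets $\cC_n$ which meet $\{|j|\leq2M\}$.

Suppose that a class is not a single set $\cC_n$ or a single component. Then each of its sets $\cC_n$ also meets $\{|j|\geq M\}$, and each of its components meets one of these sets. So $|j|\simeq M$ on the class. Thus the classes are dyadic, and we let $w_j$ be the minimum of $\jap\cdot$ on the class of $j$. There are three cases.

If $|j_3|>N$, then \eqref{wineq} follows from $\jap{j_1}\lesssim\jap{j_2}$, which is a consequence of zero momentum.

If $|j_1|\leq2M$ and $\tau'$ is large, then $J$ is balanced by H.2, and the sum vanishes.

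If $|j_1|>2M$ and $|j_3|\leq N$, then $|\sigma_1j_1+\sigma_2j_2|\leq qN$, so $|j_2|\geq M$. By H.1, equal signs would give $|\Omega(J)|\gtrsim M^\beta$. Hence $\sigma_1=-\sigma_2$, and $j_1,j_2$ are joined by an edge if $\tau'\geq\tau$. Their contributions cancel, and what remains is $O(N^{2s})=O(N^{-2s}\jap{j_1}^s\jap{j_2}^s)$.
\end{proof}

\subsection{Proof of Theorem \ref{NF}}

Apply Lemma \ref{weight} with $q=r+2$ and set $E_0=\sum w_j^{2s}|u_j|^2$. Let $H_n\in\cP_{n+2}$ be the Taylor terms of $P$. We use Lemma \ref{lie} in the Poisson algebra of zero momentum polynomials with polynomially bounded coefficients. If $|\Omega(J)|<N^{-\tau'}$ we put $\cR u^J=u^J$ and $\Gamma u^J=0$. Otherwise we put $\cR u^J=0$ and $\Gamma u^J=\im u^J/\Omega(J)$.

By \eqref{poly} and induction, $f_n,G_n,Z_n\in\cP_{n+2}$ have norm $O(N^\kappa)$. If $f$ is a bounded polynomial on $\ell^2_s$, then so is $\{f,G_n\}=df\,X_{G_n}$, and its norm is at most $O(N^\kappa)$ times that of $f$. Hence $|E_n(u)|\lesssim N^\kappa\|u\|_s^{n+2}$. By \eqref{wineq} and Young's inequality,
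\[
|\{Z_n,E_0\}(u)|\lesssim N^{\kappa+d-s}\|u\|_s^2\,\|\jap j^{s-d}u_j\|_{\ell^1}\|u\|_{\ell^1}^{n-1}\lesssim N^{\kappa+d-s}\|u\|_s^{n+2}.
\]
The same bound follows for $Y_n$.

Put $E=\sum_{n=0}^rE_n$. The last sum in \eqref{lieid} is $O(N^\kappa\eps^{r+3})$. So is the contribution to $\{E,H\}$ of the Taylor remainder of $X_P$, which is $O(\eps^{r+2})$ in $\ell^2_s$. \qed

\section{Dynamics and proof of the main result}

\subsection{Proof of Theorem \ref{main}}

Since $X_P$ is locally Lipschitz, the Cauchy problem is locally well posed in $\ell^2_s$. Suppose that $\|u(t)\|_s\leq\eps$ for $|t|\leq T$, where $T\leq\eps^{-r}$. Choose $N=\eps^{-\theta}$ with $\theta\kappa\leq1/2$, and then $s$ so large that $N^{d-s}\leq\eps^r$.

We have $\frac d{dt}E(u)=\{E,H\}(u)$. To justify this, note that $\{E,H_0\}$ is a bounded polynomial by \eqref{lieid}, and that $(e^{-\im\omega_jt}u_j)_j$ is of class $C^1$ with values in $\ell^2_s$. Theorem \ref{NF} then gives
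\[
\|u(t)\|_s^2\lesssim\|u(0)\|_s^2+\eps^{5/2},\qquad|t|\leq T.
\]
Take $\eps=C\|u(0)\|_s$ with $C$ large. For small data the last estimate improves the assumed bound by a factor $2$. By continuity the solution exists and satisfies that bound for $|t|\leq(C\|u(0)\|_s)^{-r}$. Since $r$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Proposition \ref{counter}}

Enumerate $\Z^2$ along the square spiral as $j(0)=0,j(1),\dots$. Then $e_n:=j(n+1)-j(n)$ is a unit vector, $\jap{j(n)}\simeq(1+n)^{1/2}$, and the four unit vectors occur before $n=9$. Put $\omega_e=1$ for $|e|=1$. At all other sites put $\omega_{j(n)}=n+V_n$, where the $V_n$ are independent and uniform in $[0,(1+n)^{-2}]$.

Let the partition $(\cC_n)$ consist of $\{|e|=1\}$ and of singletons. An unbalanced divisor is either a nonzero integer or contains some $V_n$ with a nonzero integer coefficient. If its indices are at most $N$, it is therefore smaller than $N^{-\tau}$ with probability $O(N^{4-\tau})$. There are $O(N^{2q})$ multi-indices to consider, so H.2 holds almost surely by Borel--Cantelli. Fix such a $V$, and let
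\[
P=\sum_{n\geq9}\big(\bar u_{j(n+1)}u_{j(n)}u_{e_n}+\text{c.c.}\big).
\]
In the variables $a_e=e^{-\im t}u_e$ and $y_n=e^{-\im nt}u_{j(n)}$, $n\geq9$, with $y_8:=0$, the equations are
\[
\dot y_n=\im\big(V_ny_n+a_{e_{n-1}}y_{n-1}+\bar a_{e_n}y_{n+1}\big),\qquad
\dot a_e=\im\sum_{n:\,e_n=e}y_{n+1}\bar y_n .
\]
The first equation has a selfadjoint generator, so $\eta:=\|y\|_{\ell^2}$ is constant and $|\dot a_e|\leq\eta^2$. In particular, solutions are global in $\ell^2_s$.

Let $\Lambda=\eps^{-2}$ and $T=\eps^{-7/2}$. Fix $0\neq g\in C_c^\infty(1,2)$ and set
\[
\tilde y_n(t)=\eps\Lambda^{-(s+1)/2}\,\im^n\,g\big((n-2\eps t)/\Lambda\big).
\]
Take $a_e(0)=\eps$ and $y(0)=\tilde y(0)$, with all other modes zero. Then $\|u(0)\|_s\simeq\eps$ and $\eta\simeq\eps^{1+s}$.

By Taylor's formula, $\dot{\tilde y}_n-\im\eps(\tilde y_{n-1}+\tilde y_{n+1})$ is $O(\eta\eps\Lambda^{-2})$ in $\ell^2$. For $0\leq t\leq T$ we have $|a_e-\eps|\leq T\eta^2$, and $V_n\leq\Lambda^{-2}$ on the support of $\tilde y$. Duhamel's formula gives
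\[
\|y(T)-\tilde y(T)\|_{\ell^2}\lesssim\eta\,(T\Lambda^{-2}+T^2\eta^2)\lesssim\eta\,(\eps^{1/2}+\eps^{2s-5})=o(\eta).
\]
Since $\tilde y(T)$ is supported in $n\geq2\eps^{-5/2}$, we get $\|u(T)\|_s\gtrsim\eta\,\eps^{-5s/4}\simeq\eps^{1-s/4}$. \qed

\section{Application to the Klein--Gordon equation}

Let $\T$ be any flat torus of dimension $d\geq1$. Let $\LL$ be the lattice indexing its Fourier modes $e^{\im j\cdot x}$, and put
\[
\omega_j=\omega(j),\qquad\omega(\xi):=\sqrt{|\xi|^2+m}.
\]

\begin{theorem}\label{KG}
For almost every $m>0$ these frequencies satisfy Hypothesis \ref{hyp}. Hence Theorem \ref{main} holds for them, with any $P\in\cP$ having a zero of order three.
\end{theorem}

This covers $\psi_{tt}-\Delta\psi+m\psi+F'(\psi)=0$, in the variables \eqref{complex} below, as well as nonlocal perturbations. Condition H.1 holds with $\beta=1$. The rest of the section proves H.2 and H.3.

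\subsection{Nonresonance conditions}

Let $k_1,\dots,k_p\in\LL$ be linearly independent, with $1\leq p\leq d$ and $|k_a|\leq qN$. Then $k_1\wedge\dots\wedge k_p$ is a nonzero element of a fixed lattice, so its norm is bounded below. By Cramer's rule,
\begin{equation}\label{cramer}
|y|\lesssim N^{d-1}\max_a|y\cdot k_a|\qquad\text{for }y\in{\rm span}(k_1,\dots,k_p).
\end{equation}
Given also $\nu_1,\dots,\nu_p\in\Sigma_q(N)$, there is a unique $v\in{\rm span}(k_1,\dots,k_p)$ with $v\cdot k_a=\nu_a$ for all $a$. Let $\cV_q(N)$ be the set of all the \emph{phase velocities} $v$ obtained in this way. It has $O(N^\kappa)$ elements. In this section $\kappa$ may depend on $q$.

\begin{lemma}\label{dioph}
For almost every $m>0$, condition H.2 holds, and for every $q$ there is $\tau$ such that, for large $N$,
\begin{equation}\label{nonnull}
\big|1-|v|^2\big|\geq N^{-\tau}\qquad\text{for all }v\in\cV_q(N).
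\end{equation}
\end{lemma}

\begin{proof}
Let $m$ vary in a compact interval $I\subset(0,\infty)$. For given $q$ and integer $N$ there are $O(N^\kappa)$ conditions. We show that each of them fails on a set of measure $O(N^{\kappa-c\tau})$, with $c=c(q,d)>0$. For large $\tau$ the lemma then follows from Borel--Cantelli.

\emph{Condition H.2.} The interval $[n,n+1]$ contains $O(\jap n^{d/2})$ of the numbers $|j|^2$. So we can choose $t_n\in(n,n+1)$ at distance $\gtrsim\jap n^{-d/2}$ from all of them. Put $t_{-1}=-1$ and $\cC_n=\{j:t_{n-1}<|j|^2<t_n\}$ for $n\geq0$. This partition is dyadic.

Let $J$ have length $p\leq q$ and all $|j_l|\leq N$, and suppose $\sum_{j_l\in\cC}\sigma_l\neq0$ for a set $\cC$ of the partition. Put $f(m)=\Omega(J)$ and $x_l=(|j_l|^2+m)^{-1}\gtrsim N^{-2}$. Then
\[
f^{(n)}(m)=c_n\sum_l\sigma_lx_l^{n-1/2},\qquad c_n\neq0.
\]
Points $x_l$ coming from different sets of the partition are at distance $\gtrsim N^{-d-4}$. So there is a function with $C^q$ norm $O(N^\kappa)$ which equals $x_l^{1/2}$ at $x_l$ if $j_l\in\cC$, and vanishes at the other $x_l$. Let $Q$ be its Newton interpolation polynomial at the distinct points $x_l$. It has degree less than $p$ and coefficients $O(N^\kappa)$, because divided differences are bounded by derivatives. Hence
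\[
1\leq\Big|\sum_l\sigma_lx_l^{-1/2}Q(x_l)\Big|\lesssim N^\kappa\max_{n<p}|f^{(n)}(m)|,
\]
and Lemma \ref{sublevel} gives the measure estimate.

\emph{Condition \eqref{nonnull}.} Fix the $k_a$ and the indices in $\nu_a=\sum_l\sigma_{a,l}\,\omega_{j_{a,l}}$. Let $v^\sigma(m)$ be the phase velocity for the choice of signs $\sigma=(\sigma_{a,l})$. The product
\[
f(m):=\prod_\sigma\big(|v^\sigma(m)|^2-1\big)
\]
is even in each square root separately. It is therefore a polynomial in $m$, of degree at most $2^{qd}$.

At $m_0=N^{2d+4}$ we have $\nu_a=n_aN^{d+2}+O(N^{-d})$, where $n_a=\sum_l\sigma_{a,l}\in\Z$. If all $n_a$ vanish, then $|v^\sigma|\lesssim N^{-1}$ by \eqref{cramer}. Otherwise $|v^\sigma|\geq\max_a|\nu_a|/|k_a|\gtrsim N^{d+1}$. Thus $|f(m_0)|\gtrsim1$ for large $N$.

Expanding $f(m_0)$ around $m\in I$, we find $\max_{n\leq2^{qd}}|f^{(n)}(m)|\gtrsim N^{-\kappa}$. On $I$, all factors of $f$ and their derivatives are $O(N^\kappa)$. If one factor is smaller than $N^{-\tau}$, then $|f|\lesssim N^{\kappa-\tau}$, and Lemma \ref{sublevel} applies again.
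\end{proof}

From now on $m$ is as in Lemma \ref{dioph}.

\subsection{An invariant cutoff}

We write $\hat\xi=\xi/|\xi|$.

\begin{lemma}\label{cutoff}
For every $q$ there is $\tau_1$ such that, for large $N$, there is $\Phi\in C^\infty(\R^d;[0,1])$ with the following properties.
\begin{itemize}
\item[(i)] $\Phi=1$ on $\{1\leq|\xi|\leq2\}$, $\Phi$ is supported in $\{1/2\leq|\xi|\leq4\}$, and $|\partial^\alpha\Phi|\lesssim N^{\tau_1|\alpha|}$.
\item[(ii)] If $k\in\LL$, $|k|\leq qN$, $|\xi|\geq N^{\tau_1}$ and $\dist(k\cdot\hat\xi,\Sigma_q(N))\leq N^{-\tau_1}$, then $\Phi((\xi+k)/\lambda)=\Phi(\xi/\lambda)$ for all $\lambda>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta_0=N^{-\tau_0}$, with $\tau_0$ to be chosen. For $k\in\LL$ with $0<|k|\leq qN$, call $\xi$ \emph{$k$-resonant} if $\dist(k\cdot\hat\xi,\Sigma_q(N))\leq\delta_0$. A \emph{path} is a polygonal line in $\mathcal A=\{1/2\leq|\xi|\leq4\}$ whose segments are of two kinds. A free segment is arbitrary. A resonant segment is parallel to a chosen $k$ and consists of $k$-resonant points. The \emph{cost} of a path is the total length of its free segments. Its \emph{rank} is the dimension of the span of the vectors $k$ of its resonant segments.

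\smallskip
\emph{Claim. There is $\kappa_0$, independent of $\tau_0$, such that for large $\tau_0$ every path of cost at most $\delta_0$ and rank at most $p$ has diameter at most $\delta_p:=N^{p\kappa_0}\delta_0$.}

\smallskip
This is clear for $p=0$. Assume it for $p-1$, and take a path of cost at most $\delta_0$, rank $p$ and diameter larger than $2\delta_{p-1}$. Let $K$ be the span of its vectors $k$. Let $y(\xi)$ be the orthogonal projection of $\hat\xi$ on $K$, and let $\xi^\perp$ be that of $\xi$ on $K^\perp$.

Every point $\xi$ of the path lies on a subpath of diameter exactly $2\delta_{p-1}$. By the inductive assumption this subpath has rank $p$. So there are a basis $k_1,\dots,k_p$ of $K$ and numbers $\nu_a\in\Sigma_q(N)$ with $|k_a\cdot\hat\xi-\nu_a|\lesssim N\delta_{p-1}$. By \eqref{cramer},
\begin{equation}\label{close}
\dist\big(y(\xi),\cV_q(N)\big)\lesssim N^d\delta_{p-1}\qquad\text{along the whole path}.
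\end{equation}
This has two consequences.
\begin{itemize}
\item Since $|y|\leq1$, \eqref{nonnull} gives $1-|y(\xi)|^2\geq\frac12N^{-\tau}$ if $\tau_0$ is large.
\item The connected set described by $y(\xi)$ is covered by $O(N^\kappa)$ balls of radius $O(N^d\delta_{p-1})$. Its diameter is therefore $O(N^{\kappa+d}\delta_{p-1})$.
\end{itemize}
Moreover, $\xi^\perp$ is constant on resonant segments, so it varies by at most $\delta_0$. Finally,
\[
\xi=\xi^\perp+\frac{|\xi^\perp|}{\sqrt{1-|y|^2}}\,y .
\]
On the convex set $\{|\xi^\perp|\leq4,\ 1-|y|^2\geq\frac12N^{-\tau}\}$ the right hand side has Lipschitz constant $O(N^{3\tau/2})$. The claim follows with $\kappa_0=\kappa+d+2\tau+1$.

\smallskip
Fix $\tau_0$ so that also $\delta_d<1/16$. Let $c(\xi)$ be the infimum of the costs of the paths joining $S=\{7/8\leq|\xi|\leq3\}$ to $\xi$. Put $\Phi_0=\max(1-c/\delta_0,0)$ on $\mathcal A$ and $\Phi_0=0$ elsewhere. Then $\Phi_0=1$ on $S$, and by the claim $\Phi_0$ vanishes at distance larger than $1/16$ from $S$. It is continuous, and it is constant on resonant segments.

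Let $\Phi$ be the convolution of $\Phi_0$ with a nonnegative mollifier supported in the ball of radius $N^{-\tau_0-2}$, and let $\tau_1=\tau_0+5$. Then (i) holds.

In the situation of (ii), let $\xi'=(\xi+tk)/\lambda$ with $0\leq t\leq1$ and $k\neq0$. Then $\dist(k\cdot\hat\xi',\Sigma_q(N))\lesssim N^{2-\tau_1}$. If $\xi'$ is in the support of $\Phi$, all points within $2N^{-\tau_0-2}$ of $\xi'$ are therefore $k$-resonant. So $k\cdot\nabla\Phi(\xi')=0$ in every case, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{KG}]
Only H.3 remains. Take $\tau=\tau_1+3$. For an edge $(i,i+k)$ we have
\[
\omega_{i+k}-\omega_i=k\cdot i/|i|+O(N^2/|i|),
\]
so Lemma \ref{cutoff}(ii) applies. Thus, for every $\lambda$, the function $\Phi(j/\lambda)$ is constant on each component. Taking $\lambda=|i|$, we see that the component of $i$ lies in $\{|i|/2\leq|j|\leq4|i|\}$.
\end{proof}

\section{The quasilinear Klein--Gordon equation}

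Let $\cD\psi=(\psi,\partial_t\psi,\nabla\psi)$, let $\cD^*$ be the formal adjoint of $\cD$ on $\R\times\T$, and let $L_0=\partial_t^2-\Delta+m$. Let $F(x,V)$ be real and smooth for $x\in\T$ and $V$ near $0\in\R^{d+2}$, with $F=O(|V|^3)$. Primes denote derivatives in $V$. Equation \eqref{intro} reads
\begin{equation}\label{ql}
L_0\psi+\cD^*F'(x,\cD\psi)=0 .
\end{equation}
We use the following norm, which is equivalent to that of $(\psi,\partial_t\psi)$ in $H^s\times H^{s-1}$:
\[
|\psi(t)|_s^2:=\sum_j\omega_j^{2s-2}\big(\omega_j^2|\psi_j(t)|^2+|\partial_t\psi_j(t)|^2\big).
\]

\begin{theorem}\label{QL}
Let $\T$ be any flat torus. For every $m>0$ outside a set of measure zero, which depends only on $\T$, and for every $F$ as above, the following holds. For every $r$ there is $s_r$ such that for every integer $s\geq s_r$ there are $\eps_0,C>0$ with this property. For real data with $\eps:=|\psi(0)|_s<\eps_0$, equation \eqref{ql} has a unique solution in $C^0(I;H^s)\cap C^1(I;H^{s-1})$, where $I=[-\eps^{-r},\eps^{-r}]$, and
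\[
\sup_{t\in I}|\psi(t)|_s\leq C\eps .
\]
\end{theorem}

\subsection{Reduction to an a priori estimate}

We use the classical local theory of quasilinear wave equations (see \cite[Ch.~VI]{Hor}) in the following form. Let $s>d/2+3$ be an integer, and let $\eta=|\psi(t_0)|_s$ be small. Then there is a unique solution for $|t-t_0|\leq c/\eta$, and it satisfies
\begin{equation}\label{local}
\sum_{k=0}^s\|\partial_t^k\psi(t)\|_{H^{s-k}}\lesssim\eta .
\end{equation}
This holds uniformly when $F$ is multiplied by a function of $t$ with bounded derivatives.

By the continuity argument used for Theorem \ref{main}, it suffices to prove the next statement.

\begin{proposition}\label{apriori}
Let $r$ be given and $s$ large. If $|\psi(t)|_s\leq\eps$ for $|t|\leq T$, where $T\leq\eps^{-r}$, then
\[
|\psi(t)|_s^2\lesssim|\psi(0)|_s^2+o(\eps^2),\qquad|t|\leq T,
\]
uniformly as $\eps\to0$.
\end{proposition}

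We first switch off the nonlinearity slowly. Let $\vartheta(t)$ equal $1$ for $|t|\leq T+1$ and $0$ for $|t|\geq T+1+\eps^{-1/2}$, with $|\vartheta^{(k)}|\lesssim\eps^{k/2}$. Continue $\psi$ outside $[-T,T]$ as the solution of
\begin{equation}\label{cut}
L_0\psi+\cD^*\big(\vartheta F'(x,\cD\psi)\big)=0 .
\end{equation}
By the local theory, and since the linear flow preserves $|\cdot|_s$, the function $\psi$ is global and satisfies \eqref{local} with $\eta=\eps$ for all $t\in\R$. In particular, $\|L_0\psi(t)\|_{H^{s-2}}\lesssim\eps^2$. The linearization of \eqref{cut} is the \emph{symmetric} operator
\[
L=L_0+\cD^*c\,\cD,\qquad c:=\vartheta F''(x,\cD\psi).
\]

The parameters are chosen in the following order. Lemma \ref{modul} below provides an integer $q$ depending only on $r$. We take $\tau_1$ and $\Phi$ from Lemma \ref{cutoff}, applied with $rq$ in place of $q$, and set
\[
N=\eps^{-\theta},\qquad\mu=\eps^{1/4},\qquad\delta=N^{-\tau_1-2},\qquad M=N^{\tau_1+5}.
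\]
Only finitely many exponents $\kappa$ occur below, and none depends on $\theta$ or $s$. We fix $\theta>0$ so small that $\mu\leq\delta$ and that every factor $N^\kappa$ is at most $\eps^{-1/4}$. Then we take $s$ large, and finally $\eps$ small.

\subsection{Low modes}

\begin{lemma}\label{low}
For $|t|\leq T+1$ one has $|\Pi_{\leq M}\psi(t)|_s^2\lesssim|\psi(0)|_s^2+o(\eps^2)$.
\end{lemma}

\begin{proof}
On this interval $\psi$ solves \eqref{ql}. The Legendre transform $\varphi=\psi_t-\partial F/\partial\psi_t$ is invertible near $0$, and $\varphi-\psi_t=O(\eps^2)$ in $H^{s-1}$. In the variables
\begin{equation}\label{complex}
u_j=\big(\omega_j^{1/2}\psi_j-\im\omega_j^{-1/2}\varphi_j\big)/\sqrt2
\end{equation}
the equation has Hamiltonian $H_0+P$, where $P=\int\tilde F(x,\psi,\varphi,\nabla\psi)\,dx$ and $\tilde F$ has a zero of order three. For $\sigma\geq d+1$ the field $X_P$ is smooth near $0$ from $\ell^2_\sigma$ to $\ell^2_{\sigma-1}$. Put $s'=s-1/2$, so that $\|u\|_{s'}\lesssim\eps$.

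Let $K=M^4$ and $v=\Pi_{\leq K}u$. Let $H_n$ be the Taylor term of degree $n+2$ of $P$, restricted to the modes $|j|\leq K$. Then
\[
\dot v=X_{H_0+\dots+H_r}(v)+e_1+e_2 ,
\]
where $e_1=\Pi_{\leq K}(X_P(u)-X_P(v))$ and $e_2$ is the Taylor remainder. They satisfy
\[
\|e_1\|_{d+1}\lesssim K^{d+2-s'}\eps,\qquad\|e_2\|_{s'}\lesssim K\eps^{r+2}.
\]

Apply Lemma \ref{lie} to polynomials in $v$. Here $\cR$ is the projection on the monomials which are balanced for the partition of H.2, and $\Gamma u^J=\im u^J/\Omega(J)$ on the other monomials. We take
\[
E_0=\sum_{n:\ \cC_n\cap\{|j|\leq M\}\neq\emptyset}\ \Big(\min_{\cC_n}\jap j\Big)^{2s'}\sum_{j\in\cC_n}|v_j|^2 .
\]
Balanced monomials commute with $E_0$, so all $Y_n$ vanish.

Let $\sigma$ be $d+1$ or $s'$. The fields $X_{H_n}$ have norm $O(K)$ as polynomial maps of $\Pi_{\leq K}\ell^2_\sigma$. This space has dimension $O(K^d)$. So the norm of a polynomial field is comparable, up to a factor $N^\kappa$, to its largest coefficient in the coordinates $\jap j^\sigma v_j$. By H.2, the maps $\cR$ and $\Gamma$ multiply each coefficient by $O(N^\kappa)$. By induction, the fields $X_{G_n}$ have norm $O(N^\kappa)$ for both values of $\sigma$.

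Consequently the polynomials $E_n$ have norm $O(N^\kappa)$ on $\ell^2_{s'}$, and norm $O(N^\kappa M^{2s})$ on $\ell^2_{d+1}$. For $E=\sum_{n=0}^rE_n$, identity \eqref{lieid} gives
\[
\Big|\frac d{dt}E(v)\Big|\lesssim N^\kappa\big(\eps^{r+3}+M^{2s}K^{d+2-s'}\eps^2\big)\lesssim N^\kappa\eps^{r+3}
\]
for large $s$. Since $|E-E_0|\lesssim N^\kappa\eps^3$ and $\|\Pi_{\leq M}u\|_{s'}^2\lesssim E_0\lesssim\|u\|_{s'}^2$, the lemma follows.
\end{proof}

\subsection{The spectrum of the coefficients}

We write $z=(t,x)$ and $D=-\im\partial_z$, with dual variables $\zeta=(\xi_0,\xi)$ or $\eta=(\eta_0,k)$. The symbol of $L_0$ is $p(\zeta)=\omega(\xi)^2-\xi_0^2$. The \emph{spectrum} of a bounded function of $z$ is the support of its Fourier transform. Put
\[
\cS_n:=\{(\eta_0,k)\in\R\times\LL\ :\ |k|\leq nN,\ \dist(\eta_0,\Sigma_n(N))\leq n\mu\}.
\]
Then $\cS_n+\cS_{n'}\subset\cS_{n+n'}$, and $|\eta|\lesssim N$ on $\cS_n$. Fix an even function $b\in C_c^\infty(-1,1)$ which equals $1$ near $0$.

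\begin{lemma}\label{modul}
There is $q$, depending only on $r$, such that $c=c^\flat+c^\sharp$, where $c^\flat$ has spectrum in $\cS_q$ and
\[
\|c^\flat\|_{L^\infty}\lesssim\eps,\qquad\|c^\sharp\|_{C^2(\R\times\T)}\lesssim\eps^{r+1}.
\]
\end{lemma}

\begin{proof}
Let $V=\cD\psi$, let $R=2r+2$, and let $a(\zeta)=\sum_\pm b\big((\xi_0\pm\omega(\xi))/\mu\big)$. The function $V^0=a(D)\Pi_{\leq N}V$ has spectrum in $\cS_1$ and is $O(\eps)$. By \eqref{cut},
\[
V=V^0+\cK\big(\vartheta F'(x,V)\big)+\Pi_{>N}V,\qquad\cK:=-\Pi_{\leq N}\,\cD\,\frac{1-a}{p}(D)\,\cD^* .
\]
On the mode $j$, partial fractions express the entries of $\cK$ as combinations of $1-a$ and $(1-a)/(\xi_0\pm\omega_j)$, with coefficients $O(N^2)$. The function $(1-b(y))/y$ is the Fourier transform of an integrable function. Hence $\cK$ has norm $O(N^\kappa/\mu)=O(\eps^{-1/2})$ on $L^\infty$. For large $s$ we also have $\Pi_{>N}V=O(\eps^R)$.

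Let $\vartheta^\flat=b(D_t/\mu)\vartheta$. Since $\eps^{1/2}/\mu=\eps^{1/4}$, the difference $\vartheta-\vartheta^\flat$ is smaller than any power of $\eps$. Let $f(x,V)$ be the Taylor polynomial of degree $R$ of $F'$ in $V$, with its coefficients projected on the modes $|k|\leq N$. Define
\[
V^{l+1}=V^0+\cK\big(\vartheta^\flat f(x,V^l)\big).
\]
The polynomial $f$ has a double zero at $V=0$, and $\vartheta F'(x,V)-\vartheta^\flat f(x,V)=O(\eps^{R+1})$. By induction, $V^l=O(\eps)$ and
\[
\|V-V^{l+1}\|_{L^\infty}\lesssim\eps^{1/2}\|V-V^l\|_{L^\infty}+\eps^R .
\]
Thus $V-V^{2R}=O(\eps^R)$.

The function $c^\flat:=\vartheta^\flat f'(x,V^{2R})$ is $O(\eps)$. It has spectrum in $\cS_q$ for some $q=q(r)$, and $c-c^\flat=O(\eps^R)$. Both $c$ and $c^\flat$ are bounded in $C^4$, by \eqref{local} and by Bernstein's inequality respectively. Interpolation gives the bound in $C^2$.
\end{proof}

\subsection{An almost commuting operator}

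Fix $\lambda\geq M$. To a symbol $a(z,\zeta)$, periodic in $x$, we associate the operator, also denoted by $a$,
\[
af(z)=\int_{\R^{d+1}}K_a(z,y)f(z-y)\,dy,\qquad K_a(z,y)=(2\pi)^{-d-1}\int e^{\im y\cdot\zeta}a(z,\zeta)\,d\zeta .
\]
We write $a\in S^\ell_n$ if $a$ is supported in $|\zeta|\leq40\lambda$, each $a(\cdot,\zeta)$ has spectrum in $\cS_{nq}$, and
\[
|\partial_\zeta^\alpha a|\lesssim N^\kappa\eps^n\lambda^{\ell-|\alpha|}.
\]
Here $\kappa$ may depend on $\alpha$. The number of derivatives used below depends only on $r$ and $d$. Integration by parts gives
\begin{equation}\label{kernel}
|K_a(z,y)|\lesssim N^\kappa\eps^n\lambda^{\ell+d+1}(1+\lambda|y|)^{-d-4}.
\end{equation}

Suppose that $f$ has spectrum in a ball of radius $O(N)$ centered at $0$. Cutting off a multiplier $\mathfrak m$ to the doubled ball $\mathcal B$, we get
\begin{equation}\label{mult}
\|\mathfrak m(D)f\|_{L^\infty}\lesssim N^{d+2}\|\mathfrak m\|_{C^{d+2}(\mathcal B)}\|f\|_{L^\infty}.
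\end{equation}
The composition $a\circ a'$ has the exact symbol
\[
\int K_a(z,y)e^{-\im y\cdot\zeta}a'(z-y,\zeta)\,dy=\big[a(z,\zeta+D_w)\,a'(w,\zeta)\big]_{w=z}.
\]
The left hand side shows that spectra add. The right hand side shows that the $\zeta$-support lies in that of $a'$, and within distance $O(N)$ of that of $a$. Apply \eqref{mult} to the multipliers $a(z,\zeta+\eta)$ and $a(z,\zeta+\eta)-a(z,\zeta)$, and to their derivatives in $\zeta$. The second multiplier gains a factor $O(N/\lambda)$, so
\begin{equation}\label{calc}
S^\ell_n\circ S^{\ell'}_{n'}\subset S^{\ell+\ell'}_{n+n'},\qquad[S^\ell_n,S^{\ell'}_{n'}]\subset S^{\ell+\ell'-1}_{n+n'}.
\end{equation}

Fix an odd function $g\in C_c^\infty(-16,16)$ with $g=1$ on $[1/4,8]$, and put
\[
W_0(\zeta)=\Phi(\xi/\lambda)\,g(\xi_0/\lambda)\in S^0_0,\qquad L^\flat=L_0+\cD^*c^\flat\cD .
\]

\begin{lemma}\label{comm}
There are $W_n\in S^0_n$ and $B_n\in S^{-1}_n$, $1\leq n\leq r$, and $e\in S^1_{r+1}$, all supported within distance $O(N)$ of the support of $W_0$, such that $W=\sum_{n=0}^rW_n$ and $B=\sum_{n=1}^rB_n$ satisfy
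\[
[L^\flat,W]=B\circ L^\flat+e .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be a smooth cutoff, equal to $1$ for $|\zeta|\leq20$ and to $0$ for $|\zeta|\geq30$. Put $A=\cD^*c^\flat\cD\,\Theta(D/\lambda)\in S^2_1$. The factor $\Theta$ has no effect in compositions with symbols supported near the support of $W_0$. So we may replace $L^\flat$ by $L_0+A$.

\emph{Step 1: the homological equation.} The symbol of $[L_0,a]$ is $\Omega(D_z,\zeta)a(\cdot,\zeta)$, where
\[
\Omega(\eta,\zeta):=p(\zeta+\eta)-p(\zeta)=2(\xi\cdot k-\xi_0\eta_0)+|k|^2-\eta_0^2 .
\]
Let $\cR$ and $\Gamma$ act on $a(\cdot,\zeta)$ as the multipliers $b(\Omega/\delta\lambda)$ and $(1-b(\Omega/\delta\lambda))/\Omega$. Then $[L_0,\Gamma a]=a-\cR a$. For $|\eta|\lesssim N$ and $|\zeta|\leq40\lambda$, each derivative of these multipliers costs $N^\kappa$ in $\eta$ and $N^\kappa/\lambda$ in $\zeta$. By \eqref{mult}, $\cR S^2_n\subset S^2_n$ and $\Gamma S^2_n\subset S^1_n$.

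Apply Lemma \ref{lie} with $H_0=L_0$, $H_1=A$, $H_n=0$ for $n\geq2$, and $E_0=W_0$. The ideal $\mathfrak h$ consists of the symbols supported in $|\zeta|\leq40\lambda$ with bounded $\zeta$-derivatives and bounded spectrum. By \eqref{calc},
\[
Z_n\in S^2_n,\qquad G_n\in S^1_n,\qquad W_n:=E_n\in S^0_n,\qquad Y_n\in S^1_n,
\]
and
\begin{equation}\label{step1}
[L_0+A,W]=\sum_{n=1}^rY_n+[A,W_r].
\end{equation}

\emph{Step 2: the $Y_n$ vanish near the mass shell.} The symbol of $[Z_n,W_0]$ is
\[
\big(W_0(\zeta)-W_0(\zeta+D_z)\big)Z_n(\cdot,\zeta).
\]
We show that it vanishes when $|p(\zeta)|\leq\delta\lambda^2$. We may assume $\lambda/3\leq|\xi|\leq5\lambda$, since otherwise both terms are zero. Then $|\xi_0|=|\xi|+O(\delta\lambda)$.

The spectrum of $Z_n(\cdot,\zeta)$ lies in $\{\eta\in\cS_{rq}:|\Omega(\eta,\zeta)|\leq\delta\lambda\}$. For $\eta$ in a small neighborhood of this set in $\R\times\LL$, we have
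\[
\big|k\cdot\hat\xi-{\rm sgn}(\xi_0)\,\eta_0\big|\lesssim\delta N+N^2/\lambda,\qquad\dist(\eta_0,\Sigma_{rq}(N))\lesssim\mu .
\]
Since $\Sigma_{rq}(N)$ is symmetric, $\dist(k\cdot\hat\xi,\Sigma_{rq}(N))\lesssim N^{-\tau_1-1}$. Lemma \ref{cutoff}(ii) gives $\Phi((\xi+k)/\lambda)=\Phi(\xi/\lambda)$. Also $g((\xi_0+\eta_0)/\lambda)=g(\xi_0/\lambda)={\rm sgn}\,\xi_0$. Thus the multiplier vanishes near the spectrum, as claimed.

Commutators with the $G_a$ move supports by $O(N)$, which changes $p$ by $O(N\lambda)\ll\delta\lambda^2$. So all the $Y_n$ are supported in $|p|\geq\frac34\delta\lambda^2$.

\emph{Step 3: division by $p$.} Define $B_0=0$ and $B_n=(Y_n-B_{n-1}\circ A)/p$. By induction, these symbols are supported in $|p|\geq\frac12\delta\lambda^2$ and belong to $S^{-1}_n$. The symbol of $B_n\circ L_0$ is $B_np$, so
\[
B\circ(L_0+A)=\sum_{n=1}^rY_n+B_r\circ A .
\]
Together with \eqref{step1}, this proves the lemma with $e=[A,W_r]-B_r\circ A$.
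\end{proof}

\subsection{High modes}

Let $\lambda$ run over the numbers $2^nM$, $n\geq0$. Let $\Pi_\lambda$ be the projector on $\lambda/4\leq|j|\leq8\lambda$, and let $h=h_\lambda$ be the projection of $\psi$ on $\lambda/8\leq|j|\leq16\lambda$. The operators of Lemma \ref{comm} satisfy $W=\Pi_\lambda W\Pi_\lambda$ and $B=B\Pi_\lambda$.

\begin{lemma}\label{para}
For large $s$ one has $\Pi_\lambda Lh=\cD^*\varrho$, with $\sup_t\|\varrho(t)\|_{L^2}\lesssim\lambda^{-5s/4}$.
\end{lemma}

\begin{proof}
Let $V=\cD\psi$, which is bounded in $H^{s-1}$. By \eqref{cut}, the identity holds with
\[
\varrho=\vartheta\,\Pi_\lambda\big(F''(x,V)\cD h-F'(x,V)\big).
\]
Split $V=V_<+V_>$ at the spatial frequency $\lambda^{3/4}$. Then
\[
F'(x,V)-F''(x,V)\cD h=F'(x,V_<)+F''(x,V)(V_>-\cD h)+O(|V_>|^2).
\]
Put $s''=s-1-d$. In $L^2$ and in $L^\infty$ we have $V_>=O(\lambda^{-3s''/4})$. So the last term is $O(\lambda^{-3s''/2})$.

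By Moser's inequality, $\|F'(x,V_<)\|_{H^{6s}}\lesssim\lambda^{9s/2}$. So the projection $\Pi_\lambda$ of the first term is $O(\lambda^{-3s/2})$.

The frequencies of $V_>-\cD h$ are at distance at least $\lambda/8$ from those of $\Pi_\lambda$. Hence only the frequencies $|j|\geq\lambda/8$ of $F''(x,V)$ contribute to the projection of the second term. That part is $O(\lambda^{-s''})$ in $L^\infty$, so the contribution is $O(\lambda^{-7s''/4})$.

All three bounds are $O(\lambda^{-5s/4})$ when $s\geq6(d+1)$.
\end{proof}

Fix $\rho_0\in C_c^\infty(-1,1)$ with $\rho_0\geq0$ and $\int\rho_0=1$. For $t_0\in\R$ put $\rho(t)=\rho_0(t-t_0)$ and $\chi(t)=\int_{-\infty}^t\rho$. Let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(\R\times\T)$, linear in the first argument. The commutator $[L,\chi]$ is a first order differential operator supported in $|t-t_0|\leq1$. We define
\[
Q_\lambda(t_0):=\tfrac12\,{\rm Im}\,\big\langle[L,\chi]Wh,h\big\rangle,\qquad Q:=\sum_\lambda\lambda^{2s-1}Q_\lambda .
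\]
We will use the norms
\[
\|f\|_*:=\|\jap{t-t_0}^{-1}f\|_{L^2(\R\times\T)},\qquad n_\lambda:=\sum_{|\alpha|\leq2}\lambda^{-|\alpha|}\|\partial_z^\alpha h_\lambda\|_* .
\]
By \eqref{local}, uniformly in $t_0$,
\begin{equation}\label{sum}
\sum_\lambda\lambda^{2s}n_\lambda^2\lesssim\eps^2,\qquad\sum_\lambda\lambda^{2s-4}\|L_0h_\lambda\|_*^2\lesssim\eps^4 .
\end{equation}
Translation by $y$ has norm $O(\jap y)$ for $\|\cdot\|_*$. So by \eqref{kernel}, an operator $a\in S^\ell_n$ has norm $O(N^\kappa\eps^n\lambda^\ell)$ for $\|\cdot\|_*$. Its commutator with a function $f(z)$ has norm $O(N^\kappa\eps^n\lambda^{\ell-1}\|f\|_{C^1})$.

\begin{lemma}\label{cons}
One has $|dQ/dt_0|\lesssim N^\kappa\eps^{r+3}$.
\end{lemma}

\begin{proof}
We have $dQ_\lambda/dt_0=-\frac12{\rm Im}\langle[L,\rho]Wh,h\rangle$. Put $A^\sharp=\cD^*c^\sharp\cD$, so that $L=L^\flat+A^\sharp$. Lemma \ref{comm} gives
\[
LW=(W+B)L+\mathcal E,\qquad\mathcal E:=e-BA^\sharp+[A^\sharp,W].
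\]
Since $L$ is symmetric and $\rho$ has compact support,
\begin{equation}\label{charge}
\langle[L,\rho]Wh,h\rangle=\langle\rho Wh,Lh\rangle-\langle\rho(W+B)Lh,h\rangle-\langle\rho\,\mathcal Eh,h\rangle .
\end{equation}
In the first two terms we may replace $Lh$ by $\Pi_\lambda Lh=\cD^*\varrho$. The operators $\cD\rho W$ and $(W+B)\cD^*$ have norm $O(N^\kappa\lambda)$. So these two terms are $O(N^\kappa\lambda^{1-5s/4}n_\lambda)$.

For the third term, write $A^\sharp=\sum_{|\alpha|\leq2}a_\alpha\partial^\alpha$, where $\|a_\alpha\|_{C^1}\lesssim\eps^{r+1}$ by Lemma \ref{modul}. Then
\[
[a_\alpha\partial^\alpha,W]=[a_\alpha,W]\partial^\alpha+a_\alpha[\partial^\alpha,W],\qquad[\partial^\alpha,W_n]\in S^1_n .
\]
Since $B$ has order $-1$ and $e\in S^1_{r+1}$, we obtain $\|\mathcal Eh\|_*\lesssim N^\kappa\eps^{r+1}\lambda\,n_\lambda$.

Multiplying by $\lambda^{2s-1}$ and using \eqref{sum}, we find
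\[
|dQ/dt_0|\lesssim N^\kappa\big(\eps^{r+3}+\eps M^{-s/4}\big).
\]
This proves the lemma for large $s$.
\end{proof}

\begin{lemma}\label{coerc}
Let $w_j=\omega_j\sum_\lambda\lambda^{2s-1}\Phi(j/\lambda)$. Then, uniformly in $t_0$,
\[
Q(t_0)=\int\rho(t)\sum_jw_j|\psi_j(t)|^2\,dt+o(\eps^2).
\]
Moreover, $0\leq w_j\lesssim\jap j^{2s}$ for all $j$, and $w_j\gtrsim\jap j^{2s}$ for $|j|\geq M$.
\end{lemma}

\begin{proof}
The bounds on $w_j$ follow from Lemma \ref{cutoff}(i).

The operator $[L,\chi]$ equals $2\rho\,\partial_t+\rho'$ plus a first order operator with coefficients $O(\eps)$. The operator $W_0$ is uniformly bounded for $\|\cdot\|_*$, because $\Phi(D_x/\lambda)$ commutes with the weight. Hence
\[
Q_\lambda={\rm Re}\,\langle\rho D_tW_0h,h\rangle+O\big((1+N^\kappa\eps\lambda)\,n_\lambda^2\big).
\]
Next,
\[
D_tW_0=\Phi(D_x/\lambda)\big(\omega(D_x)+\mathfrak b(D)L_0\big),\qquad
\mathfrak b(\zeta):=\frac{\xi_0\,g(\xi_0/\lambda)-\omega(\xi)}{\omega(\xi)^2-\xi_0^2}.
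\]
For $\lambda/2\leq|\xi|\leq4\lambda$, the numerator vanishes at $\xi_0=\pm\omega(\xi)$. Therefore $\lambda\mathfrak b$ is a smooth function of $y=\xi_0/\lambda$, and it is $O(\jap y^{-2})$ together with its derivatives, uniformly in $\xi$. It follows that $\Phi(D_x/\lambda)\mathfrak b(D)$ has norm $O(\lambda^{-1})$ for $\|\cdot\|_*$.

Multiply by $\lambda^{2s-1}$ and sum. By \eqref{sum}, the total error is $O(\eps^2/M+N^\kappa\eps^3)=o(\eps^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori} and of Theorem \ref{QL}]
Let $|t_0|\leq T$. By Lemma \ref{cons}, $Q(t_0)=Q(0)+o(\eps^2)$. By Lemma \ref{coerc}, and by \eqref{local} for $|t|\leq1$,
\begin{equation}\label{pot}
\int\rho\,\|\Pi_{>M}\psi\|_{H^s}^2\,dt\lesssim|\psi(0)|_s^2+o(\eps^2).
\end{equation}
To control the time derivative, let $f=\omega(D_x)^{s-1}\Pi_{>M}\psi$. Integration by parts gives
\[
\int\rho\,\big(\|\partial_tf\|_{L^2}^2-\|\omega(D_x)f\|_{L^2}^2\big)\,dt=\frac12\int\rho''\,\|f\|_{L^2}^2\,dt-\langle\rho L_0f,f\rangle=O(\eps^2M^{-2}+\eps^3).
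\]
Combining this with \eqref{pot} and Lemma \ref{low}, we get
\[
\int\rho\,|\psi(t)|_s^2\,dt\lesssim|\psi(0)|_s^2+o(\eps^2).
\]
Finally, \eqref{local} gives $|\psi(t_0)|_s\lesssim|\psi(t)|_s$ for $|t-t_0|\leq1$. This proves the proposition, and with it the theorem.
\end{proof}

\appendix

\section{A technical lemma}

We recall a standard estimate for sublevel sets.

\begin{lemma}\label{sublevel}
Let $I$ be a compact interval and $n\geq1$. Assume that $\|f\|_{C^{n+1}(I)}\leq A$ and that $\max_{0\leq k\leq n}|f^{(k)}|\geq\alpha>0$ at every point of $I$. Then, for $0<\eta<\alpha/2$,
\[
{\rm meas}\{m\in I:|f(m)|\leq\eta\}\leq C_{n,I}\,\frac A\alpha\Big(\frac\eta\alpha\Big)^{1/n}.
\]
\end{lemma}

\begin{proof}
Divide $I$ into $O(A/\alpha)$ intervals of length at most $\alpha/2A$. On each of them, $|f^{(k)}|\geq\alpha/2$ for some fixed $k\leq n$. If $k=0$, the interval does not meet the sublevel set. Otherwise, suppose that it meets the sublevel set in measure $\ell>0$. Choose $k+1$ points of the intersection at mutual distances at least $\ell/2k$. The $k$-th divided difference of $f$ at these points is $O(\eta\ell^{-k})$, and its modulus is at least $\alpha/(2\,k!)$. Hence $\ell\lesssim(\eta/\alpha)^{1/k}\leq(\eta/\alpha)^{1/n}$.
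\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Bam03} D.~Bambusi. Birkhoff normal form for some nonlinear PDEs. \emph{Comm. Math. Phys.} 234 (2003).

\bibitem{BBGI} D.~Bambusi, J.~Bernier, B.~Gr\'ebert, R.~Imekraz. Almost global existence for Hamiltonian PDEs on compact manifolds. arXiv:2502.17969.

\bibitem{BDGS} D.~Bambusi, J.-M.~Delort, B.~Gr\'ebert, J.~Szeftel. Almost global existence for Hamiltonian semilinear Klein--Gordon equations with small Cauchy data on Zoll manifolds. \emph{Comm. Pure Appl. Math.} 60 (2007).

\bibitem{BFLM} D.~Bambusi, R.~Feola, B.~Langella, F.~Monzani. Almost global existence for some Hamiltonian PDEs on manifolds with globally integrable geodesic flow. arXiv:2402.00521.

\bibitem{BFM} D.~Bambusi, R.~Feola, R.~Montalto. Almost global existence for some Hamiltonian PDEs with small Cauchy data on general tori. arXiv:2208.00413.

\bibitem{BG06} D.~Bambusi, B.~Gr\'ebert. Birkhoff normal form for partial differential equations with tame modulus. \emph{Duke Math. J.} 135 (2006).

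\bibitem{BLM} D.~Bambusi, B.~Langella, R.~Montalto. Growth of Sobolev norms for unbounded perturbations of the Schr\"odinger equation on flat tori. arXiv:2012.02654.

\bibitem{BFG} J.~Bernier, E.~Faou, B.~Gr\'ebert. Long time behavior of the solutions of NLW on the $d$-dimensional torus. \emph{Forum Math. Sigma} 8 (2020).

\bibitem{BB} M.~Berti, P.~Bolle. Sobolev quasi periodic solutions of multidimensional wave equations with a multiplicative potential. arXiv:1202.2424.

\bibitem{BM} M.~Berti, A.~Maspero. Long time dynamics of Schr\"odinger and wave equations on flat tori. arXiv:1811.06714.

\bibitem{Bony} J.-M.~Bony. Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires. \emph{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981).

\bibitem{Bou96} J.~Bourgain. Construction of approximative and almost periodic solutions of perturbed linear Schr\"odinger and wave equations. \emph{Geom. Funct. Anal.} 6 (1996).

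\bibitem{Bou99} J.~Bourgain. Growth of Sobolev norms in linear Schr\"odinger equations with quasi-periodic potential. \emph{Comm. Math. Phys.} 204 (1999).

\bibitem{CHL} D.~Cohen, E.~Hairer, C.~Lubich. Long-time analysis of nonlinearly perturbed wave equations via modulated Fourier expansions. \emph{Arch. Ration. Mech. Anal.} 187 (2008).

\bibitem{Del12} J.-M.~Delort. A quasi-linear Birkhoff normal forms method. Application to the quasi-linear Klein--Gordon equation on $\mathbb S^1$. \emph{Ast\'erisque} 341 (2012).

\bibitem{Del15} J.-M.~Delort. Quasi-linear perturbations of Hamiltonian Klein--Gordon equations on spheres. \emph{Mem. Amer. Math. Soc.} 234 (2015).

\bibitem{DS} J.-M.~Delort, J.~Szeftel. Long-time existence for small data nonlinear Klein--Gordon equations on tori and spheres. \emph{Int. Math. Res. Not.} (2004), 1897--1966.

\bibitem{FGI} R.~Feola, B.~Gr\'ebert, F.~Iandoli. Long time solutions for quasilinear Hamiltonian perturbations of Schr\"odinger and Klein--Gordon equations on tori. \emph{Anal. PDE} 16 (2023), 1133--1203.

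\bibitem{FM} R.~Feola, J.~E.~Massetti. On the control of high Sobolev norms for the wave equation on $\mathbb T^d$ over exponentially long times. arXiv:2606.15939.

\bibitem{Hor} L.~H\"ormander. \emph{Lectures on nonlinear hyperbolic differential equations}. Springer, 1997.

\bibitem{Mas} A.~Maspero. Growth of Sobolev norms in linear Schr\"odinger equations as a dispersive phenomenon. \emph{Adv. Math.} 411 (2022).

\bibitem{Nek} N.~N.~Nekhoroshev. An exponential estimate of the time of stability of nearly integrable Hamiltonian systems. \emph{Russian Math. Surveys} 32 (1977).

\bibitem{YL} B.~Yu, Y.~Li. Effective stability for Hamiltonian PDEs with asymptotically vanishing spectral gaps. arXiv:2607.12270.

\end{thebibliography}

\end{document}
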